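\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{microtype}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\hc}{\operatorname{hc}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\diag}{\operatorname{diag}}

\title{Counting Hamiltonian Cycles below the Rigidity Threshold\\ via Cube Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\renewcommand{\labelenumi}{\alph{enumi}.}

\begin{abstract}
\noindent
Since the refutation of the Exponential Time Hypothesis, one can decide in time $2^{o(n)}$ whether an $n$-vertex directed graph has a Hamiltonian cycle. Can the cycles also be counted exactly in subexponential time?

\smallskip
\noindent We give deterministic polynomial-space algorithms that do so in three situations.
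\begin{enumerate}
\item The graph has $n^{1+o(1)}$ arcs. More precisely, for every $\varepsilon>0$ there is an $\alpha>0$ such that average degree $n^\alpha$ admits time $O((1+\varepsilon)^n)$. A direct use of the recent algorithms for sparse constraint satisfaction is subexponential only up to average degree $2^{o(\sqrt{\log n})}$.
\item The adjacency matrix is given as the sum of a matrix of rank $o(n)$ and a matrix with $n^{1+o(1)}$ nonzero entries. Such a decomposition exists whenever the matrix is \textbf{not rigid} in the sense of Valiant.
\item The graph, of any density, has $n^{o(n)}$ cycle covers.
\end{enumerate}
The same bounds hold for the permanent. The method also solves Set Cover in subexponential time for sets of size $o(\log n)$, where the previous bound was $o(\sqrt{\log n})$ [Koana, Kumabe, and Nederlof, 2026]. We deform a sum of determinants by the heat kernels of Laplacians on the Boolean cube. The result is a polynomial whose monomials all have nearly the same degree, and the spread of the degrees grows only with the square root of the logarithm of the density. Exact counting in time $2^{o(n)}$ for arbitrary graphs remains open.
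\end{abstract}

\section{Introduction}

Dynamic programming and inclusion--exclusion count the Hamiltonian cycles of an $n$-vertex directed graph, and compute the permanent of an $n\times n$ matrix, in $O^*(2^n)$ time~\cite{Bellman,Karp,Ryser}. For a long time the improvements to exact counting left the base of the exponent close to~$2$. Li~\cite{Li} obtained $2^{n-\Omega(\sqrt n)}$ in general. For graphs of average degree $d$, Bj\"orklund, Kaski, and Koutis~\cite{BKK} used sums of Laplacian determinants to count the cycles in time $2^{n-n/d^{O(1)}}$, and Bj\"orklund and Williams~\cite{BW} obtained $2^{n-\Omega(n/d)}$.

The decision problem changed completely in 2026. Koana and Kumabe~\cite{KK} solved it in time $O(1.9133^n)$, which answered the question that motivated~\cite{BKK}. Anthropic~\cite{Ant} and OpenAI~\cite{Ope} then refuted the Exponential Time Hypothesis. Building on their algorithms, Koana, Kumabe, and Nederlof~\cite{KKN} decide directed Hamiltonicity in time $2^{O(n(\log\log n)^2/\sqrt{\log n})}$; see also~\cite{AfterETH}. They first pass to subgraphs with $O(n\log^2 n)$ arcs. This step retains one Hamiltonian cycle, but it does not preserve the number of cycles.

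For exact counting, the density of the input therefore matters. The tool behind~\cite{KKN} contracts a Boolean tensor network with $O(\sigma)$ edges and maximum degree at most $\sigma^{9/10}$ in time $2^{O(\sigma/\sqrt{\log\sigma})}$ (\cite[Theorem~D.1]{Ope}; see also~\cite{SS}). Writing down a choice of $n$ arcs out of $dn$ takes about $n\log d$ bits. The direct route thus leads to an exponent of order
\begin{equation}
\label{eq:direct}
n\cdot\frac{\log d}{\sqrt{\log n}}
\end{equation}
at best, and this is $o(n)$ only for $d=2^{o(\sqrt{\log n})}$. We show that the factor $\log d$ can essentially be moved under the square root. This brings all average degrees $n^{o(1)}$ within reach. That range is the one in Valiant's definition of matrix rigidity~\cite{Valiant}, and we obtain consequences for dense graphs as well.

\subparagraph*{Our results.}
All of our algorithms evaluate signed sums over exact covers. Let $U$ be an ordered set of $N$ elements. The {\em exterior algebra} on $U$ has one generator $e_u$ for each $u\in U$, subject to $e_u^2=0$ and $e_ue_v=-e_ve_u$. For $S\subseteq U$, let $e_S$ be the product of the $e_u$ with $u\in S$ in increasing order. The $e_S$ form a basis. We write $[e_S]F$ for the coefficient of $e_S$ in $F$, and $\tp F=[e_U]F$.

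\begin{definition}[Cover product]
A {\em cover product} on $U$ is an expression
\[
F=\prod_{i=1}^q\bigl(1+w_i\,e_{S_i}\bigr),
\]
where the {\em weights} $w_i$ are scalars and the sets $S_i\subseteq U$ are nonempty and of even size. It is {\em $d$-sparse} if $|S_i|\leq d$ for all $i$ and $\sum_i|S_i|\leq dN$.
\end{definition}

To state running times, we use the abbreviations
\[
\delta(n,d)=\sqrt{\frac{\log d}{\log n}}
\qquad\text{and}\qquad
\psi(x)=x\log^2(8/x)\quad\text{for $0<x\leq 1$}\,.
\]
Note that $\psi(\delta(n,d))$ tends to zero when $d=n^{o(1)}$. Our main technical result is proved in Sect.~\ref{sect:cube}.

\begin{theorem}[Evaluating a sparse cover product]
\label{thm:cover}
Let $\log N\leq d\leq N$ and $\delta=\delta(N,d)$. Given a $d$-sparse cover product $F$ on $N$ elements with integer weights, we can compute $\tp F$ deterministically in time $O^*(2^{O(\psi(\delta)N)})$ and polynomial space.
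\end{theorem}

For an $n\times n$ matrix $A$, let $\hc A$ be the sum of $\prod_u A_{u,\pi(u)}$ over the permutations $\pi$ that consist of a single cycle. If $A$ is the adjacency matrix of a directed graph, then $\hc A$ is the number of Hamiltonian cycles and $\per A$ is the number of cycle covers. In Sect.~\ref{sect:prelim} we express both as top coefficients of cover products on $4n$ elements. This gives the following.

\begin{theorem}[Counting in graphs with few arcs]
\label{thm:sparse}
Let $\log n\leq d\leq n$ and $\delta=\delta(n,d)$. Given an $n\times n$ integer matrix $A$ with at most $dn$ nonzero entries, we can compute $\hc A$ and $\per A$ deterministically in time $O^*(2^{O(\psi(\delta)n)})$ and polynomial space.
\end{theorem}

In particular, the Hamiltonian cycles of a graph with $n^{1+\alpha}$ arcs can be counted in time $O(c_\alpha^n)$, where $c_\alpha\to1$ as $\alpha\to0$. For polylogarithmic $d$ our exponent exceeds \eqref{eq:direct} by a power of $\log\log n$, so the gain lies at higher densities.

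A family of matrices is {\em rigid} if there are constants $\alpha,\beta>0$ such that at least $n^{1+\alpha}$ entries must be changed to reduce the rank to $\beta n$~\cite{Valiant}. In Sect.~\ref{sect:rigid} we show that any witness of non-rigidity yields a subexponential algorithm.

\begin{theorem}[Counting below the rigidity threshold]
\label{thm:nonrigid}
Let $\log n\leq d\leq n$, $\delta=\delta(n,d)$, and $0<\beta\leq1$. Suppose that an $n\times n$ matrix is given as $A=S+BC^\top$ with integer matrices $S,B,C$, where $S$ has at most $dn$ nonzero entries and $B,C$ have at most $\beta n$ columns. Then we can compute $\hc A$ and $\per A$ deterministically in time $O^*(2^{O((\psi(\delta)+\psi(\beta))n)})$ and polynomial space.
\end{theorem}

Many dense matrices are known not to be rigid~\cite{AW,DL}. In Appendix~\ref{app:dense} we deduce that the Hamiltonian cycles of every Cayley graph of $\mathbb Z_2^t$ can be counted in time $2^{o(n)}$, where $n=2^t$. We also deduce that the permanent and the Hamiltonian cycle polynomial of a Toeplitz matrix have arithmetic circuits of size $2^{o(n)}$.

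Our third result, in Sect.~\ref{sect:few}, needs no decomposition and no bound on the number of arcs.

\begin{theorem}[Counting when there are few cycle covers]
\label{thm:few}
Let $\log n\leq d\leq n$ and $\delta=\delta(n,d)$. Given $d$ and a matrix $A\in\{0,1\}^{n\times n}$ with $\per A\leq d^n$, we can compute $\hc A$ and $\per A$ deterministically in time $2^{O(\psi(\delta^{2/3})n)}$ and polynomial space.
\end{theorem}

Thus a $0/1$ permanent can be computed in subexponential time whenever its value has $o(n\log n)$ bits. The largest possible value has $\Theta(n\log n)$ bits.

Finally, Set Cover with sets of bounded size has subexponential algorithms~\cite{CMZ,KKN}, and the algorithm of~\cite{KKN} remains subexponential for sets of size $o(\sqrt{\log n})$. In Appendix~\ref{app:setcover} we extend this range to $o(\log n)$.

We do not obtain time $2^{o(n)}$ for all graphs. A random dense graph satisfies none of our hypotheses.

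\subparagraph*{The method and its precursors.}
We place the elements and the factors of a cover product on the Boolean cube of dimension $t=\Theta(\log N)$. We then let the generators diffuse along the edges of the cube, which turns $\tp F$ into a polynomial $P$. When the diffusion in a group of directions is switched off, the product falls apart into small independent pieces. Near such a point, the Taylor coefficients of $P$ of order $o(N)$ are cheap to compute.

The diffusion operator has $d^{O(1)}N$ eigenvalues. They are monomials with binomially distributed degrees, and each monomial of $P$ is a product of $N$ of them, chosen {\em without repetition}. The degrees in $P$ therefore lie in a window of width $O(N\sqrt{t\log d})$. Interpolation shares this width among the $t$ directions, which leaves $O(\delta N)$ for each.

That sparse counting problems can be solved in subexponential time is the discovery of~\cite{Ant,Ope}, and~\cite{Ope} includes an algorithm based on a layout followed by interpolation; see~\cite{DiasLima} for an account. We claim no priority for this plan, and individual steps below may have counterparts there. Our contribution is the dependence on $d$ and its consequences. The proof of Theorem~\ref{thm:cover} is self-contained and uses no result of~\cite{Ant,Ope}. Interpolating over a narrow window of Hamming weights is an idea we take from Alman and Williams~\cite{AW}. For earlier algorithmic uses of the exterior algebra, see Brand, Dell, and Husfeldt~\cite{BDH}. Barvinok~\cite{Barvinok} computed permanents and Hamiltonian cycle polynomials of matrices of fixed rank in polynomial time.

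\subparagraph*{Terminology and conventions.}
Logarithms are binary unless written $\ln$. The parameter $d$ is an integer, and $n$ and $N$ exceed a suitable absolute constant. All constants hidden by $O(\ )$ are absolute, and $O^*(\ )$ hides a polynomial in the bit length of the input. The function $\psi(x)$ increases and $\psi(x)/x$ decreases. Hence changing $x$ by a constant factor changes $\psi(x)$ by at most that factor. We write $\binom{n}{\leq m}=\sum_{j\leq m}\binom nj$ and use the bound
\begin{equation}
\label{eq:binom}
\binom{n}{\leq\beta n}\leq(\mathrm e/\beta)^{\beta n}=2^{O(\psi(\beta)n)}\qquad\text{for $0<\beta\leq1$}\,.
\end{equation}

\section{The cover product of a directed graph}
\label{sect:prelim}

This section encodes Hamiltonian cycles in the exterior algebra and records two elementary subroutines.

\subparagraph*{Even elements and determinants.}
An element of the exterior algebra is {\em even} if it is a linear combination of monomials of even degree. Even elements commute with everything. For an even element $x$ without constant term, the series $\exp(x)=\sum_j x^j/j!$ is finite. For such elements we have $\exp(x+y)=\exp(x)\exp(y)$ and $\exp(we_S)=1+we_S$. A {\em linear form} is a linear combination of the generators. If $g_1,\ldots,g_k$ are linear forms and $|X|=k$, then $[e_X]\,g_1\cdots g_k$ is the determinant of the $k\times k$ matrix of their coefficients on $X$.

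\subparagraph*{Hamiltonian cycles as a top coefficient.}
Let $V$ be a set of $n$ vertices and fix $v_0\in V$. Introduce four generators $a_v,a'_v,b_v,b'_v$ for each $v\in V$, ordered so that $e_U=\prod_v a_va'_vb_vb'_v$. Put $p_v=a_vb_v$ and $p'_v=b'_va'_v$. These are even elements with square zero, and $p_vp'_v=a_va'_vb_vb'_v$. For a matrix $A$ indexed by $V$, define
\[
\Phi_-(A)=\prod_{u,v}\bigl(1-A_{uv}\,a_ua'_v\bigr),\qquad
\Phi_+(A)=\prod_{u,v}\bigl(1+A_{uv}\,p_up'_v\bigr),\qquad
\Phi_0=\prod_{v\neq v_0}\bigl(1+b_vb'_v\bigr),
\]
and $\Phi(A)=\Phi_-(A)\Phi_+(A)\Phi_0$. Writing the factors as exponentials shows that
\begin{equation}
\label{eq:additive}
\Phi_\pm(A+A')=\Phi_\pm(A)\,\Phi_\pm(A')\,.
\end{equation}
Multiplying out gives
\begin{equation}
\label{eq:minors}
\begin{split}
\Phi_-(A)&=\sum_{X,Y}\det(-A[X,Y])\prod_{i}a_{x_i}a'_{y_i}\,,\\
\Phi_+(A)&=\sum_{X,Y}\per(A[X,Y])\prod_{i}p_{x_i}p'_{y_i}\,,
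\end{split}
\end{equation}
where $X=\{x_1<x_2<\cdots\}$ and $Y=\{y_1<y_2<\cdots\}$ range over subsets of $V$ of equal size.

The next lemma restates an identity of Goulden and Jackson~\cite{GJ}. As in the incidence assignments of~\cite{BKK}, each unwanted cycle has two realizations with opposite signs.

\begin{lemma}[Encoding]
\label{lem:encoding}
We have $\tp\Phi_+(A)=\per A$ and $\tp\Phi(A)=\hc A$.
\end{lemma}
\begin{proof}
The first identity is the term $X=Y=V$ in \eqref{eq:minors}. For the second, let $X\subseteq V\setminus\{v_0\}$ be the set of vertices $v$ for which $b_vb'_v$ is taken from $\Phi_0$. The other generators $b_v,b'_v$ must come from $\Phi_+(A)$, which therefore supplies $\prod_{v\notin X}p_vp'_v$. This leaves $\prod_{v\in X}a_va'_v$ to $\Phi_-(A)$. Hence
\[
\tp\Phi(A)=\sum_{X\subseteq V\setminus\{v_0\}}\det(-A[X,X])\,\per\bigl(A[V\setminus X,V\setminus X]\bigr)\,.
\]
In $\det(-A[X,X])$, a permutation of $X$ carries one factor $-1$ for each of its cycles, fixed points included. So a permutation of $V$ with $c$ cycles occurs with total coefficient $(1-1)^{c-1}$. This is $1$ for $c=1$ and $0$ otherwise.
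\end{proof}

\subparagraph*{Absorbing a monomial.}
Let $F$ be a cover product and let $T\subseteq U$ have even size. Obtain the cover product $F/T$ as follows. Delete all factors whose sets meet $T$, split $T$ into consecutive pairs $u<u'$, and add a factor $1+e_ue_{u'}$ for each pair. The deleted factors act as $1$ when multiplied by $e_T$. In $F/T$, only the new factors can supply the generators in $T$. Thus
\begin{equation}
\label{eq:absorb}
\tp(e_TF)=\tp(F/T)\,.
\end{equation}
The total size of the sets grows by at most $N$.

\subparagraph*{Coefficients on a small set.}
We use divide and conquer in the manner of Gurevich and Shelah~\cite{GS}.

\begin{lemma}[Small coefficients]
\label{lem:small}
Let $q\leq N^2$. Suppose that each of $f_1,\ldots,f_q$ is given in the form $1+w\,g_1\cdots g_k$, with $1\leq k\leq N$ linear forms over a commutative ring. For $X\subseteq U$, we can compute $[e_X]\,f_1\cdots f_q$ with $9^{|X|}N^{O(\log N)}$ ring operations, storing $N^{O(1)}$ ring elements.
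\end{lemma}
\begin{proof}
For $X=\emptyset$ the answer is $1$. Otherwise each contributing term has a unique first index $i$ at which the accumulated degree exceeds $|X|/2$. The coefficient is therefore
\[
\sum_{i=1}^q\ \sum_{X',Y,X''}\pm\,\bigl([e_{X'}]f_1\cdots f_{i-1}\bigr)\bigl([e_Y]f_i\bigr)\bigl([e_{X''}]f_{i+1}\cdots f_q\bigr)\,.
\]
Here $(X',Y,X'')$ ranges over the partitions of $X$ with $|X'|\leq|X|/2<|X'|+|Y|$, and the sign is given by $e_{X'}e_Ye_{X''}=\pm e_X$. The middle factor is zero or a multiple of a determinant, which can be computed without division~\cite{Berkowitz}. We compute the outer factors by at most $2q\,3^{|X|}$ recursive calls on sets of size at most $|X|/2$. The recursion has depth $O(\log N)$, and $3^{|X|}3^{|X|/2}3^{|X|/4}\cdots\leq9^{|X|}$.
\end{proof}

\section{Sparse cover products via cube Laplacians}
\label{sect:cube}

We now prove Theorems~\ref{thm:cover} and~\ref{thm:sparse}. Let $F=\prod_{i=1}^q(1+w_ie_{S_i})$ be a $d$-sparse cover product on $N$ elements, and let $\delta=\delta(N,d)$. We may assume that $\delta$ is below a small absolute constant, since otherwise Lemma~\ref{lem:small} with $X=U$ is fast enough. Put
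\[
r=\lceil\log(1/\delta)\rceil,\qquad h=\Bigl\lfloor\frac{\log N}{2r}\Bigr\rfloor,\qquad t=rh,\qquad\Delta=d^3\,.
\]
Since $\delta\geq1/\sqrt{\log N}$, we have $r=O(\log\log N)$ and hence
\begin{equation}
\label{eq:t}
\tfrac14\log N\leq t\leq\tfrac12\log N\,.
\end{equation}
For the same reason, factors of the form $N^{O(\log N)}$ and $2^{O(N/\log N)}$ are within our time bound.

\subparagraph*{Removing frequent elements.}
Call an element {\em frequent} if it lies in more than $\Delta$ of the sets. There are at most $N/d^2\leq N/\log^2N$ frequent elements. Multiply out the factors whose sets contain a frequent element. A nonzero term selects pairwise disjoint sets, each with a frequent element, so it selects at most $N/\log^2N$ sets. We can thus list the nonzero terms $w\,e_T$ in $2^{O(N/\log N)}$ steps. We absorb each $e_T$ into the product of the remaining factors by \eqref{eq:absorb}, and we treat the resulting cover products one at a time.

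From now on we assume that $q\leq N^2$, that every set has at most $\Delta$ elements, and that every element lies in at most $\Delta$ sets. An {\em incidence} is a pair $(u,i)$ with $u\in S_i$.

\subparagraph*{A layout in the cube.}
Call the points of $\{0,1\}^t$ {\em cells}. Assign to each element $u$ a cell $x(u)$ so that each cell receives at most $2N/2^t$ elements. Next we assign a cell $y(i)$ to each factor $i$ in turn.

The {\em load} of a pair of cells $(x,y)$ is the current number of incidences $(u,i)$ with $x(u)=x$ and $y(i)=y$. Call the pair {\em full} if its load is at least $4\Delta^2N/4^t$. The elements in a cell $x$ have at most $2\Delta N/2^t$ incidences, so at most $2^t/(2\Delta)$ pairs $(x,y)$ are full. Since $|S_i|\leq\Delta$, at least half of the cells $y$ have the property that $(x(u),y)$ is not full for any $u\in S_i$. Let $y(i)$ be the first such cell. This raises each load by at most $\Delta$. Because $4^t\leq N$, all final loads are at most
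\[
M=\lfloor5\Delta^2N/4^t\rfloor\,.
\]

A {\em slot} is a triple $(x,a,k)$ consisting of a {\em position} $x\in\{0,1\}^t$, a {\em displacement} $a\in\{0,1\}^t$, and a {\em number} $k\in\{1,\ldots,M\}$. The set $\Omega$ of all slots satisfies
\begin{equation}
\label{eq:slots}
|\Omega|=4^tM\leq5d^6N\leq d^7N\,.
\end{equation}
For each pair of cells $(x,y)$, give distinct numbers to the incidences $(u,i)$ with $x(u)=x$ and $y(i)=y$. The incidence with number $k$ has the {\em source slot} $(x,x\oplus y,k)$ and the {\em target slot} $(y,x\oplus y,k)$. Distinct incidences have distinct source slots and distinct target slots.

Let $E$ be the $U\times\Omega$ matrix whose column at the source slot of $(u,i)$ is the unit vector of $u$. All other columns of $E$ are zero. Observe that the column at a slot with position $x$ is supported on elements in the cell $x$.

\subparagraph*{Deforming by the Laplacian.}
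For an indeterminate $z$, let
\[
R(z)=I+\frac{z-1}{2}\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.
\]
This is the heat kernel $z^{\Lambda/2}$ of the Laplacian $\Lambda$ of a single edge. The vectors $(1,1)$ and $(1,-1)$ are eigenvectors with eigenvalues $1$ and $z$. Moreover, $R(1)$ is the identity and $R(-1)$ exchanges the two coordinates.

Divide the $t$ directions of the cube into $h$ {\em groups} of size $r$, and let $\gamma(j)$ be the group of direction $j$. Introduce one indeterminate for each group, $z=(z_1,\ldots,z_h)$. Let $K(z)$ be the block-diagonal $\Omega\times\Omega$ matrix that has, for each displacement $a$ and number $k$, the block
\begin{equation}
\label{eq:block}
\bigotimes_{j=1}^t R(z_{\gamma(j)})^{a_j}
\end{equation}
acting on the positions. This block is a heat kernel of the subgraph of the cube formed by the edges in the directions $j$ with $a_j=1$.

For an incidence $(u,i)$, let $g_{u,i}(z)$ be the linear form whose coefficient vector is the column of $EK(z)$ at the target slot of $(u,i)$. Define
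\begin{equation}
\label{eq:P}
f_i(z)=1+w_i\prod_{u\in S_i}g_{u,i}(z)
\qquad\text{and}\qquad
P(z)=\tp\prod_{i=1}^qf_i(z)\,,
\end{equation}
where the first product is taken in increasing order of $u$. Each $f_i(z)$ is even.

At $z=(-1,\ldots,-1)$, the block \eqref{eq:block} is the permutation matrix of $x\mapsto x\oplus a$. It sends each target slot to the corresponding source slot, so $g_{u,i}(-1,\ldots,-1)=e_u$. Consequently
\begin{equation}
\label{eq:base}
P(-1,\ldots,-1)=\tp F\,.
\end{equation}

\subparagraph*{The degrees lie in a narrow window.}
The entries of $K(z)$ have degree at most $t$, so $P$ has total degree at most $Nt$. Much more is true. Put $W=\lceil2N\sqrt{t\log d}\,\rceil$.

\begin{lemma}[Degree window]
\label{lem:window}
Every monomial of $P$ has total degree between $Nt/4-W$ and $Nt/4+W$.
\end{lemma}
\begin{proof}
Multiply out \eqref{eq:P}. Only products of exactly $N$ linear forms contribute to the top coefficient. Thus $P$ is a linear combination of $N\times N$ minors of $EK(z)$, with coefficients that do not depend on $z$.

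The eigenvectors of $R(z)$ do not depend on $z$ either. Hence $K(z)=HD(z)H^{-1}$, where $H$ is a constant matrix and $D(z)$ is diagonal. The entry of $D(z)$ at $\omega=(\chi,a,k)\in\Omega$ is the monomial $\prod_j z_{\gamma(j)}^{\chi_ja_j}$. By the Cauchy--Binet formula, the minor on a set $J$ of $N$ columns equals
\[
\sum_{\substack{Y\subseteq\Omega\\|Y|=N}}\det\bigl((EH)[U,Y]\bigr)\,\det\bigl(H^{-1}[Y,J]\bigr)\prod_{\omega\in Y}D(z)_{\omega\omega}\,.
\]
Put $\xi(\omega)=\sum_j\chi_ja_j-t/4$, and let $\mu$ be the average of $\xi$ over a set $Y$ in this sum. The term of $Y$ is a multiple of a monomial of degree $Nt/4+N\mu$. It remains to bound $\mu$.

For a uniformly random $\omega\in\Omega$, the $t$ bits $\chi_ja_j$ are independent with mean $1/4$. Hoeffding's lemma~\cite{Hoeffding} gives $\mathbb E\exp(\lambda\xi)\leq\exp(\lambda^2t/8)$ for all real $\lambda$. The $N$ members of $Y$ are distinct, so convexity and \eqref{eq:slots} give
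\[
\exp(\lambda\mu)\leq\frac1N\sum_{\omega\in Y}\exp(\lambda\xi(\omega))\leq\frac{|\Omega|}{N}\,\mathbb E\exp(\lambda\xi)\leq d^7\exp(\lambda^2t/8)\,.
\]
With $\lambda=4\mu/t$ we obtain $\mu^2\leq\frac72t\ln d\leq4t\log d$. Therefore $N|\mu|\leq W$.
\end{proof}

\subparagraph*{Expanding where the product falls apart.}
Put $m=\lfloor2W/h\rfloor$. By \eqref{eq:t},
\begin{equation}
\label{eq:m}
h(m+1)>2W\qquad\text{and}\qquad m\leq5rN\sqrt{\frac{\log d}{t}}\leq10\,r\delta N\,.
\end{equation}

\begin{lemma}[Local expansion]
\label{lem:local}
Let $c=(c_1,\ldots,c_h)$ consist of nonzero integers of absolute value $N^{O(1)}$, and let $1\leq l\leq h$. We can compute the univariate polynomial
\[
P\Bigl(\frac{1+\zeta}{c_l}\,c\Bigr)\bmod\zeta^{m+1}
\]
in time $O^*(2^{O(r^2\delta N)})$ and polynomial space.
\end{lemma}
\begin{proof}
Substitute $z=(1+\zeta)c/c_l$, so that $z_l=1+\zeta$. Divide the cells into $2^r$ {\em regions} according to their coordinates in group $l$. Let $U_\rho$ be the set of elements in region $\rho$. Then $|U_\rho|\leq2N/2^r\leq2\delta N$. Let $F_\rho$ be the product of the $f_i$ with $y(i)$ in region $\rho$.

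We have $R(1+\zeta)\equiv I\pmod\zeta$. By \eqref{eq:block}, an entry of $K$ between two slots with positions in different regions is therefore divisible by $\zeta$. Recall that each column of $E$ is supported in the cell of its slot. It follows that if $y(i)$ lies in region $\rho$ and $u'\notin U_\rho$, then the coefficient of $e_{u'}$ in $g_{u,i}$ is divisible by $\zeta$. Hence, for all $X\subseteq U$,
\begin{equation}
\label{eq:divisible}
\zeta^{|X\setminus U_\rho|}\quad\text{divides}\quad[e_X]F_\rho\,.
\end{equation}

The $f_i$ commute, so we may collect them by region. This gives
\begin{equation}
\label{eq:regions}
P=\sum_{(X_\rho)}\pm\prod_\rho\,[e_{X_\rho}]F_\rho\,,
\end{equation}
where the sum is over the partitions of $U$ into possibly empty sets $X_\rho$ indexed by the regions. The sign is given by $\prod_\rho e_{X_\rho}=\pm e_U$. Call an element {\em displaced} if it lies in $X_\rho\setminus U_\rho$ for some $\rho$. By \eqref{eq:divisible}, a term with more than $m$ displaced elements vanishes modulo $\zeta^{m+1}$.

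We list the remaining partitions by choosing the displaced elements and a region for each of them. By \eqref{eq:binom} and \eqref{eq:m}, their number is at most
\[
\binom{N}{\leq m}\,2^{rm}=2^{O(r^2\delta N)}\,.
\]
In each of them $|X_\rho|\leq2\delta N+m=O(r\delta N)$ for all $\rho$. Lemma~\ref{lem:small}, applied over the ring $\mathbb Q[\zeta]/(\zeta^{m+1})$, thus evaluates a term of \eqref{eq:regions} with $2^{O(r\delta N)}$ ring operations.

The entries of $K$ have coefficients of polynomial bit length with the common denominator $(2c_l)^t$. Every intermediate value is a signed sum of at most $2^{N^{O(1)}}$ products, each of $N^{O(1)}$ such entries and weights. So all numbers have polynomial bit length.
\end{proof}

\subparagraph*{Completing the algorithm.}
Let $c$ be as in Lemma~\ref{lem:local}, with pairwise distinct coordinates. We first compute $P(c)$. Put $b=\lceil Nt/4\rceil-W$. By Lemma~\ref{lem:window},
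\[
Q(s)=s^{-b}P(sc)
\]
is a polynomial in $s$ of degree at most $2W$. For $s=(1+\zeta)/c_l$, the factor $s^{-b}$ is an explicit power series in $\zeta$. So Lemma~\ref{lem:local} gives the Taylor coefficients of $Q$ of orders $0,\ldots,m$ at each of the $h$ distinct points $1/c_l$. By \eqref{eq:m}, these are more than $2W$ conditions. Hermite interpolation recovers $Q$, and with it $Q(1)=P(c)$.

The point in \eqref{eq:base} has equal coordinates, so we reach it by one more interpolation. The function
\[
\tau\mapsto P(-1-\tau,\,-1-2\tau,\,\ldots,\,-1-h\tau)
\]
is a polynomial of degree at most $Nt$. For $\tau=1,\ldots,Nt+1$ the coordinates are distinct and nonzero, and we evaluate the function as above. We then interpolate its value at $\tau=0$, which is $\tp F$.

The algorithm invokes Lemma~\ref{lem:local} polynomially many times, and $r^2\delta=O(\psi(\delta))$. Theorem~\ref{thm:cover} follows. $\qed$

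\subparagraph*{Graphs with few arcs.}
Let $A$ have at most $dn$ nonzero entries. After we omit the factors of weight zero, $\Phi(A)$ and $\Phi_+(A)$ are cover products on $N=4n$ elements. Their sets have size at most $4$ and total size at most $6dn+2n$, so they are $4d$-sparse. We have $\log N\leq4d\leq N$ and $\delta(4n,4d)\leq2\delta(n,d)$. Theorem~\ref{thm:sparse} now follows from Lemma~\ref{lem:encoding} and Theorem~\ref{thm:cover}. $\qed$

\section{Counting below the rigidity threshold}
\label{sect:rigid}

Here we prove Theorem~\ref{thm:nonrigid}. Let $L=BC^\top$, where $B$ and $C$ have $\ell\leq\beta n$ columns. By \eqref{eq:additive} and Lemma~\ref{lem:encoding},
\begin{equation}
\label{eq:split}
\hc A=\tp\bigl(\Phi(S)\,\Phi_-(L)\,\Phi_+(L)\bigr),\qquad
\per A=\tp\bigl(\Phi_+(S)\,\Phi_+(L)\bigr)\,.
\end{equation}
We write the two dense products $\Phi_\pm(L)$ as short sums of sparse expressions.

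\subparagraph*{The determinant part.}
All minors of $L$ of order greater than $\ell$ vanish. By \eqref{eq:minors}, $\Phi_-(L)$ is thus a linear combination of at most $\binom{n}{\leq\ell}^2$ even monomials. Each coefficient can be computed in polynomial time.

\subparagraph*{The permanent part.}
For $j=1,\ldots,\ell$, put $\lambda_j=\sum_uB_{uj}\,p_u$ and $\lambda_{\ell+j}=\sum_vC_{vj}\,p'_v$. These $2\ell$ elements are even, and
\[
\Phi_+(L)=\prod_{j=1}^\ell\exp(\lambda_j\lambda_{\ell+j})\,.
\]
Each $\exp(\lambda_j)-1$ is a sum of monomials of degree at least $2$, and there are $4n$ generators. So any product of more than $2n$ of these elements is zero.

Let $\Theta(Z_1,\ldots,Z_{2\ell})$ be the sum of the coefficients of $\tau^0,\ldots,\tau^{2n}$ in the formal power series
\begin{equation}
\label{eq:theta}
\prod_{j=1}^\ell\exp\Bigl(\ln\bigl(1+\tau(Z_j-1)\bigr)\cdot\ln\bigl(1+\tau(Z_{\ell+j}-1)\bigr)\Bigr)\,.
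\end{equation}
The coefficient of $\tau^i$ is homogeneous of degree $i$ in the differences $Z_j-1$. Hence $\Theta=\sum_\nu\theta_\nu Z^\nu$ is a rational polynomial of total degree at most $2n$. Under the substitution $Z_j=\exp(\lambda_j)$, all coefficients of \eqref{eq:theta} beyond $\tau^{2n}$ vanish, and the value at $\tau=1$ is $\Phi_+(L)$. Write an exponent vector as $\nu=(\nu',\nu'')$ with two halves of length $\ell$. Then
\begin{equation}
\label{eq:plus}
\Phi_+(L)=\sum_\nu\theta_\nu\exp\Bigl(\sum_{j=1}^{2\ell}\nu_j\lambda_j\Bigr)
=\sum_\nu\theta_\nu\prod_u\bigl(1+(B\nu')_u\,p_u\bigr)\prod_v\bigl(1+(C\nu'')_v\,p'_v\bigr)\,.
\end{equation}

The sum has at most $\binom{2n+2\ell}{2\ell}\leq\binom{4n}{\leq2\ell}$ terms. Each $\theta_\nu$ can be computed in polynomial time. Indeed, expand the $j$th factor of \eqref{eq:theta} modulo $\tau^{2n+1}$ as a polynomial in its three variables, and extract the coefficient of $Z_j^{\nu_j}Z_{\ell+j}^{\nu_{\ell+j}}$. Then multiply the resulting $\ell$ polynomials in $\tau$ modulo $\tau^{2n+1}$, and add up the coefficients.

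\subparagraph*{Running time.}
Substitute both expansions into \eqref{eq:split}, and absorb the monomials from $\Phi_-(L)$ by \eqref{eq:absorb}. By \eqref{eq:binom}, we obtain a linear combination of $2^{O(\psi(\beta)n)}$ top coefficients of cover products with integer weights. In each product, the sets have size at most $4$ and total size at most $(6dn+2n)+4n+4n\leq4d\cdot4n$. So each product is $4d$-sparse, and Theorem~\ref{thm:cover} evaluates it in time $O^*(2^{O(\psi(\delta)n)})$. Processing the terms one at a time takes polynomial space. This proves Theorem~\ref{thm:nonrigid}. $\qed$

\section{Counting when there are few cycle covers}
\label{sect:few}

We turn to Theorem~\ref{thm:few}. View $A$ as the adjacency matrix of a directed graph, possibly with loops. Put
\[
\beta=\delta^{2/3},\qquad\ell=\lceil\beta n\rceil,\qquad D=\lceil(3d)^{2/\beta}\rceil\,.
\]
Then $\log D/\log n=O(\delta^2/\beta)=O(\beta^2)$. We may assume that $\beta$ is below a small absolute constant, since otherwise inclusion--exclusion~\cite{Karp,Ryser} is fast enough. In particular, $\log n\leq D\leq n$ and $\delta(n,D)=O(\beta)$.

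\subparagraph*{A sparse subgraph that nearly contains every cycle cover.}
If the graph has no cycle cover, both answers are zero. Otherwise, start with an empty set $S$ of arcs. Find a cycle cover with the largest number of arcs outside $S$, which is an assignment problem. If this number is at most $\ell$, stop. If not, add the arcs of the cycle cover to $S$ and repeat.

To bound the number of rounds, we use the van der Waerden inequality in the form proved by Gurvits~\cite{Gurvits}. It states that every nonnegative $n\times n$ matrix satisfies
\begin{equation}
\label{eq:vdw}
\per A\geq\frac{n!}{n^n}\ \inf_{x_1,\ldots,x_n>0}\frac{\prod_u\sum_vA_{uv}x_v}{\prod_vx_v}\,.
\end{equation}

\begin{lemma}[Few rounds]
If $\per A\leq d^n$, then fewer than $D$ cycle covers are added to $S$.
\end{lemma}
\begin{proof}
Suppose not. Let $\Pi$ be the average of the permutation matrices of the first $D$ cycle covers. This matrix is doubly stochastic and has at least $n+(D-1)\ell$ nonzero entries. In each row, all nonzero entries except for one largest entry lie in $[1/D,1/2]$. On this interval $x\ln(1/x)\geq(\ln D)/D$, by concavity and because $D\geq4$. With sums and products taken over the nonzero entries of $\Pi$, we get
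\[
\eta=\sum_{u,v}\Pi_{uv}\ln\frac1{\Pi_{uv}}\geq(D-1)\,\ell\,\frac{\ln D}{D}\geq\frac\ell2\ln D\geq n\ln(3d)\,.
\]
We have $A_{uv}=1$ whenever $\Pi_{uv}>0$. The weighted inequality of arithmetic and geometric means, applied in each row, therefore gives
\[
\prod_u\sum_vA_{uv}x_v\geq\prod_{u,v}\Bigl(\frac{x_v}{\Pi_{uv}}\Bigr)^{\Pi_{uv}}=\mathrm e^\eta\prod_vx_v\,.
\]
Now \eqref{eq:vdw} yields $\per A\geq(3d/\mathrm e)^n>d^n$, a contradiction.
\end{proof}

\subparagraph*{Counting.}
Identify the final set $S$ with its $0/1$ matrix, which has at most $Dn$ nonzero entries, and put $L=A-S$. The identities \eqref{eq:split} hold for this $L$ as well.

A term that contributes to a top coefficient in \eqref{eq:split} uses each $a_u$ and each $a'_v$ exactly once. Its arcs therefore form a cycle cover, and at most $\ell$ of them lie outside $S$. So we may restrict the expansions \eqref{eq:minors} of $\Phi_-(L)$ and $\Phi_+(L)$ to $|X|=|Y|\leq\ell$.

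At most $\binom{n}{\leq\ell}^4=2^{O(\psi(\beta)n)}$ products of monomials remain. Ryser's formula~\cite{Ryser} and Gaussian elimination give the coefficient of each in time $O^*(2^\ell)$ and polynomial space. We absorb each nonzero product by \eqref{eq:absorb}. The result is a $4D$-sparse cover product on $4n$ elements, which Theorem~\ref{thm:cover} evaluates in time $2^{O(\psi(\beta)n)}$. This proves Theorem~\ref{thm:few}. $\qed$

\newpage
\begin{center}
{\LARGE\sffamily\bfseries APPENDIX}
\end{center}

\appendix

\section{Set Cover with sets of sublogarithmic size}
\label{app:setcover}

In the {\em $k$-Set Cover} problem we are given a family $\mathcal F$ of subsets of $\{1,\ldots,n\}$, each of size at most $k$. We seek the least number $\mathrm{sc}(\mathcal F)$ of members whose union is the whole set. If there is no cover, then $\mathrm{sc}(\mathcal F)=\infty$. We use the following sparsification result.

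\begin{lemma}[Koana, Kumabe, and Nederlof~{\cite[Lemma~4.1]{KKN}}]
\label{lem:kkn}
Let $1\leq\ell\leq n/(2k)$ be an integer and let $D=(6n/(k\ell))^k$. In time $O^*(2^{k\ell}D^{2\ell})$ and polynomial space, one can list at most $D^\ell$ subfamilies $\mathcal F_i\subseteq\mathcal F$ such that $|\mathcal F_i|\leq2D\ell$ for all $i$ and $\mathrm{sc}(\mathcal F)=\min_i\mathrm{sc}(\mathcal F_i)$.
\end{lemma}

\begin{theorem}[Set Cover]
Let $\log\log n\leq k\leq\log n$ and $\beta=\sqrt{k/\log n}$. Then $k$-Set Cover can be solved deterministically in time $O^*\bigl(2^{O(\beta\log^{5/2}(8/\beta)\,n)}\bigr)$ and polynomial space. In particular, it can be solved in time $O^*(2^{o(n)})$ whenever $k=o(\log n)$.
\end{theorem}
\begin{proof}
We may assume that $\beta$ is below a small absolute constant, since otherwise inclusion--exclusion suffices. Apply Lemma~\ref{lem:kkn} with $\ell=\lfloor\beta n/k\rfloor$. Then $D\leq(12/\beta)^k$. Both the time spent and the number of subfamilies are $O^*(2^{O(\beta\log(8/\beta)n)})$.

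Fix a subfamily $\mathcal F_i$, and let $\mathcal G$ consist of the nonempty subsets of its members. Then $\mathrm{sc}(\mathcal F_i)$ is the least number of parts in a partition of $\{1,\ldots,n\}$ into members of $\mathcal G$. Introduce two generators $e_u,e'_u$ for each element $u$, ordered so that the top monomial is $\prod_ue_ue'_u$. The coefficient of $w^j$ in
\[
\tp\prod_{X\in\mathcal G}\Bigl(1+w\prod_{u\in X}e_ue'_u\Bigr)
\]
is the number of such partitions with $j$ parts. It thus suffices to evaluate this expression for $w=0,1,\ldots,n$ and interpolate.

The sets of this cover product have size at most $2k$ and total size at most
\[
2k\cdot2^k\cdot2D\ell\leq(24/\beta)^k\cdot2n\,.
\]
So the product is $d$-sparse for $d=\lceil(24/\beta)^k\rceil$. We have $\log(2n)\leq d\leq2n$ and $\delta(2n,d)=O(\beta\sqrt{\log(8/\beta)})$. Theorem~\ref{thm:cover} gives the stated bound.
\end{proof}

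\section{Dense instances of Theorem~\ref{thm:nonrigid}}
\label{app:dense}

An {\em $(\ell,d)$-splitting} of a square matrix is an expression $S+BC^\top$ for it in which $B$ and $C$ have at most $\ell$ columns and $S$ has at most $d$ nonzero entries in each row. A diagonal matrix has a $(0,1)$-splitting. The identity
\begin{equation}
\label{eq:product}
(S_1+L_1)(S_2+L_2)=S_1S_2+L_1(S_2+L_2)+S_1L_2
\end{equation}
turns an $(\ell_1,d_1)$-splitting and an $(\ell_2,d_2)$-splitting into an $(\ell_1+\ell_2,d_1d_2)$-splitting of the product.

\subparagraph*{Cayley graphs of the Boolean cube group.}
The Walsh--Hadamard matrix is not rigid~\cite{AW}. We include an explicit splitting, since our algorithm needs one as input.

\begin{theorem}[Cayley graphs of $\mathbb Z_2^t$]
Let $n=2^t$, and let $A_{xy}=f(x\oplus y)$ for a given function $f:\{0,1\}^t\to\mathbb Z$. Then $\hc A$ and $\per A$ can be computed deterministically in time $O^*(2^{o(n)})$ and polynomial space.
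\end{theorem}
\begin{proof}
Identify vectors with subsets of $\{1,\ldots,t\}$. Let $Z_{wx}=1$ if $w\subseteq x$, and $Z_{wx}=0$ otherwise. All but $o(n)$ subsets have size within $t^{2/3}$ of $t/2$. When restricted to these subsets, $Z$ has at most $\binom{t}{\leq2t^{2/3}}=n^{o(1)}$ nonzero entries in each row and column. The other entries lie in $o(n)$ rows and columns. This gives explicit integer $(o(n),n^{o(1)})$-splittings of $Z$ and $Z^\top$.

By the binomial theorem, the matrix $H_{xy}=(-1)^{|x\cap y|}$ equals $Z^\top\diag((-2)^{|w|})Z$. Moreover, $nA=H\diag(Hf)H$. By \eqref{eq:product}, we obtain an integer $(o(n),n^{o(1)})$-splitting of $nA$ in polynomial time. Apply Theorem~\ref{thm:nonrigid} to $nA$ and divide by $n^n$.
\end{proof}

\subparagraph*{Toeplitz matrices.}
Dvir and Liu~\cite{DL} proved that, for every fixed $\alpha>0$, the discrete Fourier matrix of order $n$ has an $(o(n),n^\alpha)$-splitting over $\mathbb C$. We use only the existence of these splittings, so the next result is nonuniform. It covers in particular the adjacency matrices of all circulant graphs.

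\begin{theorem}[Toeplitz matrices]
Let $A_{uv}=x_{u-v}$ for $1\leq u,v\leq n$, where $x_{1-n},\ldots,x_{n-1}$ are indeterminates. The polynomials $\hc A$ and $\per A$ have arithmetic circuits of size $2^{o(n)}$ over $\mathbb C$.
\end{theorem}
\begin{proof}
Once the support of $S$ is fixed, the algorithm of Theorem~\ref{thm:nonrigid} performs a fixed sequence of additions and multiplications on rational constants and the entries of $S,B,C$. It is therefore an arithmetic circuit in these entries, and it is valid over every commutative ring containing $\mathbb Q$.

Fix $0<\alpha<1/4$. The matrix $A$ is a submatrix of a circulant matrix of order $2n$. That circulant is the product of the Fourier matrix, a diagonal matrix of linear forms in the $x_j$, and the inverse Fourier matrix. The inverse is a scalar multiple of the complex conjugate of the Fourier matrix, so it has a splitting with the same parameters. By \eqref{eq:product}, $A$ has an $(o(n),(2n)^{2\alpha})$-splitting whose entries are constants or linear forms in the $x_j$. We obtain circuits of size $2^{O(\psi(\sqrt\alpha)n)+o(n)}$. Since $\alpha$ can be arbitrarily small, the minimum circuit size is $2^{o(n)}$.
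\end{proof}

\begin{thebibliography}{99}

\bibitem{AfterETH}
After ETH: Directed Hamiltonicity in subexponential time. arXiv:2612.06420, 2026.

\bibitem{AW}
J.~Alman and R.~Williams. Probabilistic rank and matrix rigidity. In {\em Proc.\ STOC}, 2017.

\bibitem{Ant}
Anthropic. A $2^{o(n)}$ time algorithm for 3-SAT. Hexagon:2610.00577v1, 2026.

\bibitem{Barvinok}
A.~I. Barvinok. Two algorithmic results for the traveling salesman problem. {\em Math.\ Oper.\ Res.}, 21:65--84, 1996.

\bibitem{Bellman}
R.~Bellman. Dynamic programming treatment of the travelling salesman problem. {\em J.~ACM}, 9:61--63, 1962.

\bibitem{Berkowitz}
S.~J. Berkowitz. On computing the determinant in small parallel time using a small number of processors. {\em Inform.\ Process.\ Lett.}, 18:147--150, 1984.

\bibitem{BKK}
A.~Bj\"orklund, P.~Kaski, and I.~Koutis. Directed Hamiltonicity and out-branchings via generalized Laplacians. In {\em Proc.\ ICALP}, 2017. arXiv:1607.04002.

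\bibitem{BW}
A.~Bj\"orklund and R.~Williams. Computing permanents and counting Hamiltonian cycles by listing dissimilar vectors. In {\em Proc.\ ICALP}, 2019.

\bibitem{BDH}
C.~Brand, H.~Dell, and T.~Husfeldt. Extensor-coding. In {\em Proc.\ STOC}, 2018.

\bibitem{CMZ}
L.~Chen, Y.~Mao, and G.~Zhang. Refuting the Set Cover Conjecture via decision sparsification. arXiv:2612.05587, 2026.

\bibitem{DiasLima}
F.~Dias and Y.~Lima. Limits and constants of OpenAI's claimed ETH refutation. arXiv:2611.00517, 2026.

\bibitem{DL}
Z.~Dvir and A.~Liu. Fourier and circulant matrices are not rigid. {\em Theory Comput.}, 16(20):1--48, 2020.

\bibitem{GJ}
I.~P. Goulden and D.~M. Jackson. The enumeration of directed closed Euler trails and directed Hamiltonian circuits by Lagrangian methods. {\em European J.\ Combin.}, 2:131--135, 1981.

\bibitem{GS}
Y.~Gurevich and S.~Shelah. Expected computation time for Hamiltonian path problem. {\em SIAM J.\ Comput.}, 16:486--502, 1987.

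\bibitem{Gurvits}
L.~Gurvits. Van der Waerden/Schrijver--Valiant like conjectures and stable (aka hyperbolic) homogeneous polynomials: one theorem for all. {\em Electron.\ J.\ Combin.}, 15:R66, 2008.

\bibitem{Hoeffding}
W.~Hoeffding. Probability inequalities for sums of bounded random variables. {\em J.\ Amer.\ Statist.\ Assoc.}, 58:13--30, 1963.

\bibitem{Karp}
R.~M. Karp. Dynamic programming meets the principle of inclusion and exclusion. {\em Oper.\ Res.\ Lett.}, 1:49--51, 1982.

\bibitem{KK}
T.~Koana and S.~Kumabe. Breaking the $2^n$ barrier for directed Hamiltonicity. arXiv:2609.39062, 2026.

\bibitem{KKN}
T.~Koana, S.~Kumabe, and J.~Nederlof. Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers. arXiv:2612.05927, 2026.

\bibitem{Li}
B.~Li. Counting perfect matchings and Hamiltonian cycles faster. arXiv:2309.15422.

\bibitem{Ope}
OpenAI. The Exponential Time Hypothesis is false. Preprint, 2026.

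\bibitem{Ryser}
H.~J. Ryser. {\em Combinatorial Mathematics}. Mathematical Association of America, 1963.

\bibitem{SS}
C.~Strassle and B.~Subercaseaux. Simulating nondeterministic Turing machines in subexponential deterministic time. arXiv:2611.11832, 2026.

\bibitem{Valiant}
L.~G. Valiant. Graph-theoretic arguments in low-level complexity. In {\em Proc.\ MFCS}, pages 162--176, 1977.

\end{thebibliography}

\end{document}
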